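# Mixing for progressions of every length in groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that progressions $x,xg,\dots,xg^k$ of any fixed length mix in $\mathrm{SL}_d(\mathbb F_q)$, with an error that is a negative power of $q$. This was conjectured by Tao and was known only for at most three terms. The proof works in every characteristic, and for all simply connected simple groups of bounded rank over $\mathbb F_q$. Its geometric input is the decoupling of monodromy that underlies Tao's algebraic regularity lemma.

## 1. Introduction

Gowers [Go] showed that the pattern $(x,g,xg)$ is equidistributed in dense subsets of a finite group with no small nontrivial representations. He asked whether the same holds for progressions. The previous results are as follows.

* Tao [T2, Theorem 1.4] proved mixing for $(x,xg,xg^2)$ in $\mathrm{SL}_d(\mathbb F_q)$, with error $O_d(q^{-\min(d-1,2)/8})$. He conjectured there that this extends to every length, possibly with a smaller exponent.
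* Peluse [P1] obtained the asymptotic count of three-term progressions in all nonabelian finite simple groups. Bhangale, Harsha and Roy [BHR] obtained it in all quasirandom groups.
* For four terms, Tao [T2, Theorem 1.5] treated $\mathrm{SL}_2(\mathbb F_q)$ with $g$ restricted to be diagonalisable over $\mathbb F_q$, and with error $o(1)$.

To my knowledge, the conjecture was open for every $d\ge2$ and every length at least four, even with error $o(1)$. We prove it in full.

**Theorem 1.** *For all $r,k\ge1$ there are $C,\varepsilon>0$ with the following property. Let $\mathbf G$ be a simply connected, absolutely almost simple algebraic group of rank at most $r$ over $\mathbb F=\mathbb F_q$, and let $G=\mathbf G(\mathbb F)$. If $f_0,\dots,f_k:G\to\mathbb C$ are bounded by $1$, then*
$$\mathbb E_{g\in G}\Big|\mathbb E_{x\in G}\prod_{n=0}^k f_n(xg^n)-\prod_{n=0}^k\mathbb E f_n\Big|\le Cq^{-\varepsilon}.$$

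The case $\mathbf G=\mathrm{SL}_d$ is Tao's conjecture. The estimate passes to quotients, so it holds for the finite simple groups of Lie type of bounded rank other than the Suzuki and Ree groups. We do not treat arbitrary quasirandom groups.

It follows that a subset of $G$ of density $\alpha$ contains $(\alpha^{k+1}+O(q^{-\varepsilon}))|G|^2$ progressions with $k+1$ terms. Only $O(|G|/q)$ elements have order at most $k$. Hence a set containing no progression of $k+1$ distinct terms has size $O(|G|^{1-\varepsilon'})$ for some $\varepsilon'>0$.

For four or more terms in $\mathrm{SL}_2(\mathbb F_p)$, the earlier bounds of this kind come from passing to a coset of a cyclic subgroup (see [Sa]). Even with the quasipolynomial bounds announced in [O], that method cannot save a power, because of Behrend's construction.

**Method.** In proving the algebraic regularity lemma, Tao [T1] computes correlations of definable sets by applying the Lang–Weil estimate to a fibre product of étale covers. The key point is that the monodromies of the covers decouple when their branch divisors have no common component. In §2 we apply this idea to translates of the cover that lists the eigenvalues of $g$. It shows that the events "$ga_i$ is diagonalisable over $\mathbb F$" are nearly independent.

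The Cauchy–Schwarz scheme of [T1] does not apply to progressions [T2, Remark 1.6], so we use a different one.

1. For certain "smooth" functions, this independence shows that restricting to diagonalisable $g$ does not change the average over progressions (§4).
2. An exact relation $\sum_n\sigma_n(xg^n)=0$ in an abelian group that holds for many $(x,g)$ can be corrected to a smooth one. It therefore holds for many diagonalisable $g$, and an argument in a Borel subgroup shows that it is trivial (§5).
3. Degree lowering and induction on $k$ reduce Theorem 1 to such exact relations (§6).

Several other ideas are borrowed. The use of a Borel subgroup comes from [T2], and degree lowering is due to Peluse [P2]. Lemma 9 is a concatenation statement in the spirit of [TZ, KKL]. Lemma 10 adapts the self-correction of [BLR].

**Conventions.** Constants may depend on $r$, $k$ and other parameters described as bounded. They never depend on $q$, on the functions, or on auxiliary finite sets and abelian groups. We may assume that $q$ exceeds any given constant. A quantity is *negligible* if it is $O(q^{-\varepsilon})$ for a constant $\varepsilon>0$.

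The assertion "if $X$ is *large*, then $Y$ is *large*" means that there is a constant $C$ such that
$$0<\delta\le\tfrac12,\quad q\ge\delta^{-C},\quad X\ge\delta\qquad\Longrightarrow\qquad Y\ge\delta^C.$$
When a family of quantities is called large, the lower bound is uniform. A subset of a finite set is large if its density is large. We chain only boundedly many such implications, and a quantity whose largeness leads to a contradiction is negligible. We freely use the fact that a bounded nonnegative function with large mean is large on a large set.

## 2. The group and its Weyl cover

### Standard facts

A *torus* of $G$ means the group $T$ of $\mathbb F$-points of a maximal torus defined over $\mathbb F$. Let $W$ be the Weyl group. We use the following standard facts (see [Ca]).

* There are $O(1)$ conjugacy classes of tori, and the centre has size $O(1)$.
* Each torus has size $\gg q$ and is generated by at most $r$ elements.
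* All but a proportion $O(1/q)$ of the elements of $G$, and of each torus, are regular semisimple.
* The centraliser of a regular semisimple element is a torus, and the element has at most $|W|$ conjugates in any torus.

Put $T^*=\{t^{k!}:t\in T\}$, a subgroup of bounded index in $T$. A regular element conjugate into $T$ equals $ctc^{-1}$ for between $|T|$ and $|W||T|$ pairs $(c,t)\in G\times T$. So for every $\Phi:G\to[0,1]$,
$$\mathbb E_g\Phi(g)\le\sum_T\mathbb E_{c\in G,\,t\in T}\Phi(ctc^{-1})+O(1/q),\tag{1}$$
$$\mathbb E_{c\in G,\,t\in T^*}\Phi(ctc^{-1})\ll\mathbb E_g\Phi(g)+1/q,\tag{2}$$
where the sum is over representatives of the classes of tori.

Every nontrivial irreducible representation $\rho$ of $G$ has dimension $\gg q$ [LS]. This gives the case $k=1$ of Theorem 1 [T2, Lemma 1.3]. By inversion, that case also holds with $gx$ in place of $xg$.

Gluck's bound [Gl] states that $|\operatorname{tr}\rho(g)|\ll q^{-1/2}\dim\rho$ for such $\rho$ and all noncentral $g$. By Schur's lemma, if $H\le G$ has size $\gg q$ and $\rho$ is a unitary representation with no nonzero invariant vector, then
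$$\big\|\mathbb E_{c\in G,\,t\in H}\,\rho(ctc^{-1})\big\|_{\rm op}\ll q^{-1/2}.\tag{3}$$

Fix a maximal torus $\mathbf T_0$ in a Borel subgroup, both defined over $\mathbb F$, and let $T_0=\mathbf T_0(\mathbb F)$. The highest root is fixed by Frobenius. Its root subgroup and coroot give homomorphisms $u:\mathbb F\to G$ and $\beta:\mathbb F^\times\to T_0$, with $u$ injective, such that
$$\beta(\mu)u(z)\beta(\mu)^{-1}=u(\mu^2z).\tag{4}$$

Let $\nu(g)$ be the number of regular elements of $T_0$ conjugate to $g$. Centralisers of these elements are connected, so by Lang's theorem conjugacy may be taken either in $G$ or in $\mathbf G$. We have $0\le\nu\le|W|$, and for $\Phi\ge0$,
$$\mathbb E_g\nu(g)\Phi(g)\le\mathbb E_{c\in G,\,t\in T_0}\Phi(ctc^{-1}).\tag{5}$$

For $\mathrm{SL}_d$, the torus $T_0$ is the diagonal one, $u(z)=I+zE_{1d}$, and $\beta(\mu)=\operatorname{diag}(\mu,1,\dots,1,\mu^{-1})$. Here $\nu(g)=d!$ if $g$ has $d$ distinct eigenvalues in $\mathbb F$, and $\nu(g)=0$ otherwise.

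### Decoupling

**Lemma 2.** *If $N$ is bounded and $a_1,\dots,a_N\in G$ are distinct modulo the centre, then*
$$\mathbb E_g\prod_{i=1}^N\nu(ga_i)=1+O(q^{-1/2}).$$

*Proof.* Let $\pi:\mathbf G\to\mathbf T_0/W$ be the Steinberg map, which for $\mathrm{SL}_d$ is the characteristic polynomial. Then $\sum_g\prod_i\nu(ga_i)=|Y(\mathbb F)|$, where
$$Y=\{(g,t_1,\dots,t_N):\ t_i\in\mathbf T_0\text{ regular},\ \pi(t_i)=\pi(ga_i)\}.$$
This variety has dimension $\dim\mathbf G$ and bounded complexity. By the Lang–Weil estimate [LW], it suffices to prove that it is geometrically irreducible. We now work over $\overline{\mathbb F}$.

*One cover.* Let $\mathbf D\subset\mathbf G$ be the complement of the regular semisimple locus. By Steinberg [St], $\pi$ maps the open set $\mathbf G_{\rm reg}$ of all regular elements smoothly onto $\mathbf T_0/W$, with irreducible fibres. Hence
$$X=\mathbf G_{\rm reg}\times_{\mathbf T_0/W}\mathbf T_0$$
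is smooth and irreducible. It is finite over $\mathbf G_{\rm reg}$, and over $\mathbf G\setminus\mathbf D$ it is an étale Galois cover with group $W$.

The reflection in a root fixes the kernel of that root pointwise. It therefore fixes a prime divisor of $X$ pointwise. Thus every reflection lies in an inertia group above a component of $\mathbf D$.

*The branch divisors are distinct.* Each component of $\mathbf D$ is invariant under conjugation, since $\mathbf G$ is connected. Suppose that $D_1a=D_2$ for two components. The group $\{z:D_1z=D_1\}$ is a proper closed normal subgroup, so it is finite. Conjugating the equation $D_1a=D_2$ shows that this group contains $cac^{-1}a^{-1}$ for every $c$. By connectedness these commutators are trivial, so $a$ is central. Hence no two of the sets $\mathbf Da_i^{-1}$ have a common component.

*The compositum.* Let $L_i$ be the function field of the pullback of $X$ by $g\mapsto ga_i$. Let $\Gamma\le W^N$ be the Galois group of $L_1\cdots L_N$ over $\overline{\mathbb F}(\mathbf G)$. An inertia group of $\Gamma$ above a component of $\mathbf Da_i^{-1}$ surjects onto the corresponding inertia group of $L_i$. Its image in every other factor is trivial, because the other fields are unramified there.

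So $\Gamma$ contains every reflection of every factor, and $\Gamma=W^N$. Since $Y$ is the fibre product of these étale covers over a dense open subset of $\mathbf G$, it is irreducible. ∎

## 3. Cauchy–Schwarz tools

Let a finite abelian group $H$ act on a finite set $X$. For $h\in H^s$ and $\omega\in\{0,1\}^s$, put $h^\omega=\prod_ih_i^{\omega_i}$. With $\mathcal C$ denoting complex conjugation, define
$$\Delta_hf(x)=\prod_\omega\mathcal C^{|\omega|}f(xh^\omega),\qquad\|f\|_{U^s(H)}^{2^s}=\mathbb E_{x,h}\Delta_hf(x).$$
When $s=0$, $\Delta_h$ is the identity. Functions on $H$ carry the translation action.

**Lemma 3.** *Let finite abelian groups $H_1,\dots,H_s$ have commuting actions on a finite set $\Omega$. If $b_i$ is $1$-bounded and $H_i$-invariant for each $i$, then for every $F:\Omega\to\mathbb C$,*
$$\big|\mathbb E_\Omega Fb_1\cdots b_s\big|^{2^s}\le\mathbb E_{z\in\Omega}\,\mathbb E_{h_i\in H_i}\prod_\omega\mathcal C^{|\omega|}F(zh_1^{\omega_1}\cdots h_s^{\omega_s}).$$

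*Proof.* Average over $H_1$ and use Cauchy–Schwarz to remove $b_1$. For fixed $h_1$ and $i>1$, the function $b_i(z)\overline{b_i(zh_1)}$ is still $H_i$-invariant. Apply induction and Hölder's inequality. ∎

For a torus $T$, with subgroups acting on $G$ by right multiplication, put
$$\|f\|_T^{2^{k+1}}=\mathbb E_{c\in G}\|f\|_{U^{k+1}(cT^*c^{-1})}^{2^{k+1}}=\mathbb E_{a,b\in G}\|t\mapsto f(atb)\|_{U^{k+1}(T^*)}^{2^{k+1}}.$$

**Lemma 4.** *For $1$-bounded $f_0,\dots,f_k$ and each $0\le j\le k$,*
$$\mathbb E_{c\in G,\,t\in T}\Big|\mathbb E_x\prod_{n=0}^kf_n(xct^nc^{-1})\Big|\le\|f_j\|_T.$$

*Proof.* By Hölder's inequality we may fix $c$. Replacing $T$ by $cTc^{-1}$, we must bound $\mathbb E_{x,t}\,\zeta(t)\prod_nf_n(xt^n)$ by $\|f_j\|_{U^{k+1}(T^*)}$, where $|\zeta|=1$.

For $n\ne j$ put $e_n=k!/(j-n)$, and let $h\in T$ act by $(x,t)\mapsto(xh^{-ne_n},th^{e_n})$. This fixes $xt^n$. The further action $(x,t)\mapsto(xh^{k!},t)$ fixes $\zeta(t)$. These $k+1$ actions commute, and each multiplies $xt^j$ by $h^{k!}$. Apply Lemma 3. ∎

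**Lemma 5.** *Let $F=\mathbb E_\theta\Phi_\theta$ be an average of $1$-bounded functions on a finite abelian group $H$. For $s\ge2$,*
$$\|F\|_{U^s}^{4^{s-1}}\le\mathbb E_{h\in H^{s-2}}\max_{\xi\in\widehat H}\big|\widehat{\Delta_hF}(\xi)\big|\,\big|\mathbb E_\theta\widehat{\Delta_h\Phi_\theta}(\xi)\big|.$$

*Proof.* In terms of the Gowers inner product, $\|F\|_{U^s}^{2^s}=\mathbb E_\theta\langle\Phi_\theta,F,\dots,F\rangle_{U^s}$. Apply Cauchy–Schwarz in directions $3,\dots,s$. Each time, keep the half of the cube containing the vertex $0$ and bound the other half by $1$. With Hölder's inequality in $\theta$, this gives
$$\|F\|_{U^s}^{4^{s-1}}\le\mathbb E_h\langle\mathbb E_\theta\Delta_h\Phi_\theta,\Delta_hF,\Delta_hF,\Delta_hF\rangle_{U^2},$$
which is an identity when $s=2$. The inner product has modulus at most $\sum_\xi|\mathbb E_\theta\widehat{\Delta_h\Phi_\theta}(\xi)||\widehat{\Delta_hF}(\xi)|^3$. Now use Parseval's identity. ∎

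The next lemma is a variant of Peluse's theorem [P2]. We prove it because we need it in every characteristic.

**Lemma 6.** *Let $l,e\ge1$ be bounded and let $\varphi:\mathbb F\to\mathbb C$ be $1$-bounded. If*
$$\Big|\mathbb E_{y,z\in\mathbb F}\,\mathbb E_{\mu\in(\mathbb F^\times)^l}\prod_{\omega\in\{0,1\}^l}\mathcal C^{|\omega|}\varphi\big(y+z(\mu^\omega)^e\big)\Big|$$
*is large, then $|\mathbb E\varphi|$ is large.*

*Proof.* List the polynomials $(\mu^\omega)^e-1$ as $P_0=0,P_1,\dots,P_m$. Then $P_1,\dots,P_m$ are linearly independent. By the Schwartz–Zippel bound, any nontrivial linear combination of them vanishes with probability $O(1/q)$. After the shift $y\mapsto y-z$, the lemma is the case $j=m$ of the following claim.

*Claim.* Let $\varphi_0,\dots,\varphi_j$ be $1$-bounded and let $\xi_{j+1},\dots,\xi_m$ be additive characters. If
$$\Big|\mathbb E_{y,z,\mu}\prod_{i\le j}\varphi_i(y+zP_i)\prod_{i>j}\xi_i(zP_i)\Big|\tag{6}$$
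is large, then all the $\xi_i$ are trivial and $|\mathbb E\varphi_0|$ is large.

For $j=0$, this follows by averaging over $y$ and $z$. For $j\ge1$ we use induction. Put
$$\Phi_{z,\mu}(v)=\prod_{i<j}\varphi_i\big(v+z(P_i-P_j)\big)\prod_{i>j}\xi_i(zP_i),\qquad F=\mathbb E_{z,\mu}\Phi_{z,\mu}.$$
Then (6) equals $|\mathbb E\varphi_jF|$, so $\|F\|_2^2=\mathbb E_{\mu,v,z}\overline{F(v)}\Phi_{z,\mu}(v)$ is large.

For all but a proportion $O(1/q)$ of $\mu$, the values $P_i(\mu)$ are distinct. For such $\mu$, apply Lemma 3 to the actions $(v,z)\mapsto(v+h,z-h/(P_i-P_j))$ for $i<j$, together with $(v,z)\mapsto(v+h,z)$. It shows that $\|F\|_{U^{j+1}}$ is large.

Suppose that $\|F\|_{U^s}$ is large, where $2\le s\le j+1$. By Lemma 5, for a large set of $h$ there is a character $\xi$ such that $|\widehat{\Delta_hF}(\xi)|$ and $|\mathbb E_{z,\mu}\widehat{\Delta_h\Phi_{z,\mu}}(\xi)|$ are both large. After substituting $v=y+zP_j$, the second quantity has the form (6) with $j-1$ in place of $j$. Its zeroth function is $\bar\xi\Delta_h\varphi_0$, and its $j$th character is $\bar\xi$. By induction, $\xi$ is trivial. Therefore $\|F\|_{U^{s-1}}^{2^{s-1}}=\mathbb E_h|\mathbb E\Delta_hF|^2$ is large.

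Iterating, we find that $|\mathbb EF|$ is large. But $|\mathbb EF|$ is (6) for $j-1$, with $\xi_j$ trivial. The claim follows by induction. ∎

## 4. Transference to diagonalisable shifts

Fix a torus $T$ and bounded integers $n,s\ge1$. Choose $c_1,\dots,c_n\in G$ and $h_1,\dots,h_n\in(T^*)^s$ uniformly and independently. The *random cube rooted at* $p\in G$ is
$$p_\omega=p\,(c_1h_1^\omega c_1^{-1})\cdots(c_nh_n^\omega c_n^{-1}),\qquad\omega\in\{0,1\}^s.$$
For any factorisation $p=y_0y_1\cdots y_n$, this cube has the same joint law as
$$\big(y_0\,(c_1h_1^\omega c_1^{-1})\,y_1\cdots y_{n-1}\,(c_nh_n^\omega c_n^{-1})\,y_n\big)_\omega.\tag{7}$$
Indeed, moving the $y_i$ to the left only replaces $c_i$ by $(y_i\cdots y_n)^{-1}c_i$. Define the nonlinear operator
$$\mathcal Sf(p)=\mathbb E\prod_{\omega\ne0}\mathcal C^{|\omega|+1}f(p_\omega).$$
Call a function *$n$-smooth* if it equals $\mathcal S\mathcal Sf$ for some $1$-bounded $f$, some torus $T$ and some bounded $s$.

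We first show that, for most factorisations, the $c_i$ in (7) may be taken equal. For $y\in G^{n+1}$ and $c\in G$, put
$$B_f(y;c)=\mathbb E_h\prod_{\omega\ne0}\mathcal C^{|\omega|+1}f\big(y_0(ch_1^\omega c^{-1})y_1\cdots(ch_n^\omega c^{-1})y_n\big).$$

**Lemma 7.** *If $f$ is $1$-bounded, then $\mathbb E_y|\mathcal Sf(y_0\cdots y_n)-\mathbb E_cB_f(y;c)|^2\ll q^{-1/2}$.*

*Proof.* Let $G^n$ act on $G^{n+1}$ by
$$y\mapsto(y_0c_1,\ c_1^{-1}y_1c_2,\ \dots,\ c_n^{-1}y_n).$$
For $K\le G^n$, let $P_K$ be the orthogonal projection onto the $K$-invariant functions. Let $G_{\rm diag}$ be the diagonal subgroup and let $H=(T^*)^n$. The function $B=B_f(\,\cdot\,;1)$ is $H$-invariant, because $T^*$ is abelian. By (7), we must bound $\|v\|_2^2$, where $v=P_{G_{\rm diag}}B-P_{G^n}B$. We have
$$\|v\|_2^2=\langle v,B\rangle=\langle P_Hv,B\rangle\le\|P_Hv\|_2.$$

Split $v$ into $G^n$-isotypic components $v_\rho$. Each is $G_{\rm diag}$-invariant, and the trivial component is zero. If $\rho=\rho_1\otimes\dots\otimes\rho_n$ with $\rho_i$ nontrivial, then
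$$\|P_Hv_\rho\|_2^2\le\mathbb E_{t\in T^*}\langle\rho_i(t)v_\rho,v_\rho\rangle=\mathbb E_{c,t}\langle\rho_i(ctc^{-1})v_\rho,v_\rho\rangle\ll q^{-1/2}\|v_\rho\|_2^2.$$
The equality uses diagonal invariance, and the last step is (3). Summing over $\rho$ gives $\|P_Hv\|_2\ll q^{-1/4}\|v\|_2$. Hence $\|v\|_2\ll q^{-1/4}$. ∎

**Proposition 8.** *If $f_0$ is $1$-bounded and $f_n$ is $n$-smooth for $1\le n\le k$, then*
$$\mathbb E_{x,g}(\nu(g)-1)\prod_{n=0}^kf_n(xg^n)$$
*is negligible.*

*Proof.* **Step 1: separating the occurrences of $g$.** Write $f_n=\mathcal S(\mathcal S\varphi_n)$. Expand the outer $\mathcal S$ using (7) and the factorisation $xg^n=(xg)\cdot g\cdots g\cdot1$. This expresses $\prod_{n\ge1}f_n(xg^n)$ as an average, over parameters independent of $(x,g)$, of a product $L_1\cdots L_m$ with $m$ bounded. Each factor has the form
$$L_j=\mathcal S\varphi(xga_1ga_2\cdots ga_n),$$
where $n,s,T$, the $1$-bounded function $\varphi$ and the $a_i$ depend on $j$. For each fixed $j$, the elements $a_1,\dots,a_n$ are independent. Each is distributed as $ctc^{-1}$, with $c\in G$ and $t\in T^*$ uniform.

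**Step 2: aligning the tori.** The argument of $\mathcal S\varphi$ in $L_j$ is the product of the entries of
$$y=(xg,\ a_1g,\ \dots,\ a_{n-1}g,\ a_n).$$
Fix $g$ and apply (2) to each $a_i$. It shows that the expectation of any bounded nonnegative function of $y$ is at most a constant times its uniform average, plus $O(1/q)$. By Lemma 7 we may therefore replace each $L_j$ in turn by $\mathbb E_{c_j}B_\varphi(y;c_j)$, with negligible error.

Now fix $x$ and all the $a_i$, and expand the functions $B_\varphi$. It remains to bound, uniformly, an average
$$I=\mathbb E_{g,c_1,\dots,c_m,h}\,(\nu(g)-1)\prod_{j=1}^m\prod_{\omega\ne0}b_{j,\omega}.$$
Here $b_{j,\omega}$ is $\varphi$ or $\bar\varphi$ evaluated at
$$x\,(gc_jh_{j,1}^\omega)\,c_j^{-1}a_1\,(gc_jh_{j,2}^\omega)\,c_j^{-1}a_2\cdots(gc_jh_{j,n}^\omega)\,c_j^{-1}a_n.$$
Thus $b_{j,\omega}$ depends only on $c_j$ and the elements $gc_jh_{j,i}^\omega$. The tuples $h_{j,i}$ have entries in $T_j^*$, where $T_j$ is the torus belonging to $L_j$.

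**Step 3: commuting actions.** Make the bijective change of variables
$$g=z_0z_1\cdots z_m,\qquad c_j=(z_j\cdots z_m)^{-1},$$
so that $gc_j=z_0\cdots z_{j-1}$. For each $(j,\omega)$, choose an index $\ell$ with $\omega_\ell=1$. Let $t\in T_j^*$ act by replacing $z_{j-1}$ with $z_{j-1}t$, and by multiplying the $\ell$th entry of every $h_{j,i}$ by $t^{-1}$.

This action fixes $c_j$ and every $gc_jh_{j,i}^\omega$, so it fixes $b_{j,\omega}$. Actions with different $j$ change different variables, and those with the same $j$ commute because $T_j^*$ is abelian. Let $M$ be the number of pairs $(j,\omega)$. Lemma 3 gives
$$|I|^{2^M}\le\mathbb E_{z,t}\prod_{\eta\in\{0,1\}^M}\big(\nu(z_0A_\eta)-1\big),$$
where the $t_{j,\omega}\in T_j^*$ are uniform and independent, and
$$A_\eta=t_1(\eta)z_1\cdots t_m(\eta)z_m,\qquad t_j(\eta)=\prod_{\omega\ne0}t_{j,\omega}^{\eta_{j,\omega}}.$$

**Step 4: decoupling.** If $\eta\ne\eta'$, some variable $t_{j,\omega}$ occurs exactly once in one of $A_\eta,A_{\eta'}$ and not in the other. So the $A_\eta$ are distinct modulo the centre with probability $1-O(1/q)$. When they are, expand the product over $\eta$ and apply Lemma 2 to the average over $z_0$. The main terms cancel, and $|I|^{2^M}\ll q^{-1/2}$. ∎

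## 5. Exact relations along progressions

Let $A$ be any finite abelian group, written additively, and let $\chi$ range over $\widehat A$. Suppose that $H$ acts on $X$ and that $\sigma:X\to A$. Put $\partial_h\sigma(x)=\sum_\omega(-1)^{|\omega|}\sigma(xh^\omega)$. For $Y\subseteq X$, orthogonality of characters gives
$$\mathbb P_{x\in X,\,h\in H^s}\big(xh^\omega\in Y\text{ for all }\omega,\ \partial_h\sigma(x)=0\big)=\mathbb E_\chi\|1_Y\cdot\chi\circ\sigma\|_{U^s(H)}^{2^s}.\tag{8}$$
We say that $\sigma$ is *polynomial on $Y$ along $H$, of order $s$,* if (8) is large. We call a point $x$ *$H$-good* if $\mathbb P_{h\in H^{k+1}}(\partial_h\sigma(x)=0)$ is large.

**Lemma 9.** *Let boundedly many finite abelian groups $H_1,\dots,H_m$ have commuting actions on $X$. Let $Y\subseteq X$ be large, and suppose that every point of $Y$ is $H_i$-good for every $i$. Then $\sigma$ is polynomial on $Y$ along every subgroup $K\le H_1\times\dots\times H_m$, of an order depending only on $m$ and $k$.*

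*Proof.* The case $m=0$ is trivial, with order $1$. By induction, $\sigma$ is polynomial on $Y$ along $H=H_1\times\dots\times H_{m-1}$, of some order $s$. Choose $x\in X$, $h\in H^s$, and $v_\omega\in H_m^{k+1}$ for each nonzero $\omega\in\{0,1\}^s$, all independently.

With large probability, all the $xh^\omega$ lie in $Y$ and $\partial_h\sigma(x)=0$. Given such $x$ and $h$, the events $\partial_{v_\omega}\sigma(xh^\omega)=0$ are independent, and each has large probability. So with large probability,
$$x\in Y\quad\text{and}\quad\sigma(x)=\sum_{\omega\ne0}\sum_{\eta\ne0}(-1)^{|\omega|+|\eta|}\sigma(xh^\omega v_\omega^\eta).$$
The probability of this event is
$$\mathbb E_\chi\mathbb E_{x,h,v}\,1_Y(x)\chi(\sigma(x))\prod_{\omega,\eta\ne0}\mathcal C^{|\omega|+|\eta|+1}\chi\big(\sigma(xh^\omega v_\omega^\eta)\big).$$

For each $(\omega,\eta)$, choose $i$ and $\ell$ with $\omega_i=\eta_\ell=1$. Let $(\kappa,\kappa')\in K\le H\times H_m$ act by
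$$x\mapsto x\kappa\kappa',\qquad h_i\mapsto h_i\kappa^{-1},\qquad v_{\omega,\ell}\mapsto v_{\omega,\ell}\kappa'^{-1}.$$
This fixes the factor indexed by $(\omega,\eta)$, and all these actions commute. By Lemma 3, $\mathbb E_\chi\|1_Y\cdot\chi\circ\sigma\|_{U^{s'}(K)}$ is large for $s'=(2^s-1)(2^{k+1}-1)$. Apply Hölder's inequality and (8). ∎

Given $\sigma:G\to A$ and a torus $T$, call $(p,c)\in G^2$ a *good pair* if $p$ is $cT^*c^{-1}$-good. By (8), for $S\subseteq G$,
$$\mathbb E_\chi\|1_S\cdot\chi\circ\sigma\|_T\text{ is large}\ \Longrightarrow\ \text{the set of good pairs }(p,c)\text{ with }p\in S\text{ is large}.\tag{9}$$

**Lemma 10.** *Let $1\le n\le k$, and suppose that $\mathbb E_\chi\|1_S\cdot\chi\circ\sigma\|_T$ is large. Then there are $A$-valued random variables $\tilde\sigma(p)$, $p\in G$, such that:*

1. *for every $\chi$, the function $p\mapsto\mathbb E\chi(\tilde\sigma(p))$ is $n$-smooth;*
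2. *$\mathbb P(\tilde\sigma(p)=\sigma(p))$ is large for every $p$ in a large subset of $S$.*

*Proof.* By (9), there is a large $S_1\subseteq S$ such that each $p\in S_1$ forms a good pair with a large set of $c$.

*Claim.* There is $s=s(n,k)$ such that every large $S'\subseteq S_1$ has a large subset $S''$ with the following property. For each $p\in S''$, with large probability the random cube rooted at $p$ lies in $S'$ and satisfies $\sum_\omega(-1)^{|\omega|}\sigma(p_\omega)=0$.

To prove this, let $X=G^{n+1}$, with the bijective coordinates $p=y_0\cdots y_n$ and $c_i=(y_i\cdots y_n)^{-1}$ for $1\le i\le n$. Let $H_i=T^*$ act by $y_{i-1}\mapsto y_{i-1}t$. These actions commute, and the $i$th sends $p$ to $pc_itc_i^{-1}$. The set
$$Y=\{y:\ p\in S',\ (p,c_i)\text{ is a good pair for all }i\}$$
is large. Its points are $H_i$-good for the function $y\mapsto\sigma(p)$. By Lemma 9, this function is polynomial on $Y$ along $(T^*)^n$. The product map sends a uniformly random cube for this action to the random cube rooted at a uniformly random $p$. The claim follows by averaging.

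Apply the claim to $S_1$ to obtain $S_2$, and then to $S_2$ to obtain $S_3$. For any $p\in G$, take a random cube $(p_\omega)$ rooted at $p$, and then independent random cubes $(p_{\omega,\eta})_\eta$ rooted at the $p_\omega$. Set
$$\tilde\sigma(p)=\sum_{\omega,\eta\ne0}(-1)^{|\omega|+|\eta|}\sigma(p_{\omega,\eta}).$$
Then $\mathbb E\chi(\tilde\sigma(p))=\mathcal S\mathcal S(\chi\circ\sigma)(p)$, which proves the first assertion. If $p\in S_3$, then with large probability the first cube lies in $S_2$ and the alternating sum of $\sigma$ vanishes on every cube chosen. In that event $\tilde\sigma(p)=\sigma(p)$. ∎

**Proposition 11.** *Let $S\subseteq G$ and $\sigma_0,\dots,\sigma_k:G\to A$. If the set*
$$R_0=\Big\{(x,g)\in S\times G:\ \sum_{n=0}^k\sigma_n(xg^n)=0\Big\}$$
*is large in $G^2$, then $\sigma_0$ is constant on a large subset of $S$.*

*Proof.* Write $f_{0,\chi}=1_S\cdot\chi\circ\sigma_0$.

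**Step 1: smoothing.** We construct large sets $R_0\supseteq R_1\supseteq\dots\supseteq R_k$. Suppose that $R_{n-1}$ has density $\alpha$. Let $S_n$ be the set of $p$ with $\mathbb P_g((pg^{-n},g)\in R_{n-1})\ge\alpha/2$. Then
$$\mathbb E_\chi\mathbb E_{x,g}\,1_{S_n}(xg^n)\prod_{i=0}^k\chi(\sigma_i(xg^i))\ge\alpha/2.$$
By (1) and Lemma 4, $\mathbb E_\chi\|1_{S_n}\cdot\chi\circ\sigma_n\|_T$ is large for some $T$. Lemma 10 supplies $\tilde\sigma_n$, and a large set $S_n'\subseteq S_n$ at each point of which $\tilde\sigma_n=\sigma_n$ with large probability. Put $R_n=\{(x,g)\in R_{n-1}:xg^n\in S_n'\}$. This set is large by the definition of $S_n$.

Take $\tilde\sigma_1,\dots,\tilde\sigma_k$ independent, and put $f_{n,\chi}(p)=\mathbb E\chi(\tilde\sigma_n(p))$. Since $R_k$ is large, so is
$$\mathbb P\Big(x\in S,\ \sigma_0(x)+\sum_{n=1}^k\tilde\sigma_n(xg^n)=0\Big)=\mathbb E_\chi\mathbb E_{x,g}\prod_{n=0}^kf_{n,\chi}(xg^n).$$

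**Step 2: transference.** By Proposition 8, inserting the weight $\nu(g)$ changes this average by a negligible amount. By (5) and Lemma 4, $\mathbb E_\chi\|f_{0,\chi}\|_{T_0}$ is therefore large. By (9), there is a large set $\mathcal P$ of pairs $(p,c)$ with $p\in S$ that are good for $\sigma_0$ and the particular torus $T_0$.

**Step 3: the Borel subgroup.** Let $X=G\times\mathbb F\times G$, and for $(a,z,b)\in X$ put $p=au(z)b$. Two commuting copies of $T_0^*$ act on $X$, by $a\mapsto at$ and by $b\mapsto tb$. They send $p$ to $pctc^{-1}$, with $c=b^{-1}u(-z)$ and $c=b^{-1}$ respectively. Let $Y\subseteq X$ be the set on which both of these pairs $(p,c)$ belong to $\mathcal P$. Its density is
$$\mathbb E_{p,c}\Big(\mathbb P_z\big((p,cu(z))\in\mathcal P\big)\Big)^2,$$
which is large by Cauchy–Schwarz.

Apply Lemma 9 to the function $\sigma_0(p)$ on $X$ and the subgroup $K=\{(\beta(\mu)^{k!},\beta(\mu)^{-k!}):\mu\in\mathbb F^\times\}$. By (4), this subgroup moves $p$ to $au(\mu^ez)b$, where $e=2\cdot k!$. Hence, for some bounded $l$,
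$$\mathbb E_\chi\mathbb E_{a,z,b}\,\mathbb E_{\mu\in(\mathbb F^\times)^l}\prod_\omega\mathcal C^{|\omega|}f_{0,\chi}\big(a\,u(z(\mu^\omega)^e)\,b\big)$$
is large. Indeed, this is the probability that all the displayed points lie in $S$ and that the alternating sum of $\sigma_0$ on them vanishes.

Replace $a$ by $au(y)$ and average over $y\in\mathbb F$. Lemma 6, applied to the functions $z\mapsto f_{0,\chi}(au(z)b)$, shows that $\mathbb E_{\chi,a,b}|\mathbb E_zf_{0,\chi}(au(z)b)|^2$ is large. On the other hand, (3) with $H=u(\mathbb F)$ gives, for every $1$-bounded $f$,
$$\mathbb E_{a,b}|\mathbb E_zf(au(z)b)|^2=\mathbb E_{p,b,z}\,f(pb^{-1}u(z)b)\overline{f(p)}=|\mathbb Ef|^2+O(q^{-1/2}).$$
Thus $\mathbb E_\chi|\mathbb Ef_{0,\chi}|^2=\mathbb P_{x,x'}\big(x,x'\in S,\ \sigma_0(x)=\sigma_0(x')\big)$ is large. Fixing a suitable $x'$ completes the proof. ∎

## 6. Proof of Theorem 1

Let $k\ge2$ and assume Theorem 1 for $k-1$. After the change of variable $x\mapsto xg$, it says that for all $1$-bounded $\varphi_1,\dots,\varphi_k$,
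$$\mathbb E_g\Big|\mathbb E_x\prod_{n=1}^k\varphi_n(xg^n)-\prod_{n=1}^k\mathbb E\varphi_n\Big|\quad\text{is negligible.}\tag{10}$$

In the next two lemmas, $H$ is any finite abelian group and $f_1,\dots,f_k:H\times G\to\mathbb C$ are $1$-bounded. The operators $\Delta_h$ act on the first variable. We write $\widehat H$ additively.

**Lemma 12.** *Let $S\subseteq G$ and $\sigma_0:G\to\widehat H$. If*
$$\Theta=\mathbb E_{x,g}\,1_S(x)\Big|\mathbb E_{t\in H}\,\sigma_0(x)(t)\prod_{n=1}^kf_n(t,xg^n)\Big|$$
*is large, then $\sigma_0$ is constant on a large subset of $S$.*

*Proof.* Fix $1\le j\le k$. We show that $\Theta$ stays large when $f_j$ is replaced by a suitable function $\psi_j(t)\,\sigma_j(y)(t)$, with $\psi_j$ $1$-bounded and $\sigma_j:G\to\widehat H$.

Remove the absolute value in $\Theta$ by inserting phases $\zeta(x,g)$. With these phases and the other functions fixed, the average is a linear functional of the function in position $j$. It has the form $\varphi\mapsto\langle\varphi,f'\rangle$ for a $1$-bounded $f'$ on $H\times G$. If we replace $f_j$ by any $\varphi$, the new value of $\Theta$ is at least $|\langle\varphi,f'\rangle|$. By Cauchy–Schwarz, $\langle f',f'\rangle\ge\Theta^2$, so we may assume that $f_j=f'$.

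The $U^2$ norm bounds every Fourier coefficient. Hence
$$\mathbb E_{x,g}\Big\|\prod_{n=1}^kf_n(\cdot,xg^n)\Big\|_{U^2}^4=\mathbb E_{t\in H,\,h\in H^2}\,\mathbb E_{x,g}\prod_{n=1}^k\Delta_hf_n(t,xg^n)$$
is large. By (10), so is
$$\mathbb E_{t,h}|\mathbb E_y\Delta_hf'(t,y)|^2=\mathbb E_{y,y'}\big\|f'(\cdot,y)\overline{f'(\cdot,y')}\big\|_{U^2}^4.$$
Fix $y'$ for which the average over $y$ is large, and put $\psi_j=f'(\cdot,y')$. A $1$-bounded function $\varphi$ on $H$ satisfies $\|\varphi\|_{U^2}^4\le\max|\hat\varphi|^2$. So we can choose characters $\sigma_j(y)$ and phases $\zeta'(y)$ such that $\zeta'(y)\psi_j(t)\sigma_j(y)(t)$ has large inner product with $f'$. Substitute this function for $f_j$. The phase $\zeta'(y)$ disappears inside the absolute value, which gives the required replacement.

Do this for $j=1,\dots,k$ in turn, and let $\psi=\psi_1\cdots\psi_k$. For a large set of $(x,g)\in S\times G$, the character $\xi=\sum_{n=0}^k\sigma_n(xg^n)$ then has $|\mathbb E_t\psi(t)\xi(t)|$ large. By Parseval's identity, at most $\delta^{-2}$ characters satisfy $|\mathbb E\psi\xi|\ge\delta$. So a single value $\xi$ occurs for a large set of $(x,g)$. Replace $\sigma_1$ by $\sigma_1-\xi$ and apply Proposition 11 with $A=\widehat H$. ∎

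**Lemma 13.** *Let $w$ be $1$-bounded, let $s\ge2$ be bounded, and put*
$$F_x(t)=\mathbb E_g\,w(g)\prod_{n=1}^kf_n(t,xg^n).$$
*If $\mathbb E_x\|F_x\|_{U^s(H)}$ is large, then $\mathbb E_x\|\psi F_x\|_{U^{s-1}(H)}$ is large for some $1$-bounded $\psi:H\to\mathbb C$.*

*Proof.* Apply Lemma 5 to each $F_x$, with $\theta=g$. For a large set of $h\in H^{s-2}$, we obtain a large set $S_h\subseteq G$ and a map $\sigma_h:G\to\widehat H$ such that both
$$\big|\mathbb E_t\,\sigma_h(x)(t)\,\Delta_hF_x(t)\big|\qquad\text{and}\qquad\mathbb E_g\Big|\mathbb E_t\,\sigma_h(x)(t)\prod_{n=1}^k\Delta_hf_n(t,xg^n)\Big|$$
are large for all $x\in S_h$.

By Lemma 12 and the second bound, $\sigma_h$ takes a constant value $\xi_h$ on a large subset of $S_h$. By the first bound, $\mathbb E_x|\mathbb E_t\xi_h(t)\Delta_hF_x(t)|$ is large. Inserting phases in $x$ and applying Cauchy–Schwarz in $t$, we find that $\mathbb E_{x,x'}|\mathbb E_t\Delta_h(F_x\overline{F_{x'}})(t)|$ is large.

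Square and average over $h$. It follows that $\mathbb E_{x,x'}\|F_x\overline{F_{x'}}\|_{U^{s-1}}^{2^{s-1}}$ is large. Take $\psi=\overline{F_{x'}}$ for a suitable $x'$. ∎

The family $\psi F_x$ has the same form as $F_x$, since $\psi$ can be absorbed into $f_1$. Thus Lemma 13 can be iterated.

*Completion of the proof of Theorem 1.* Let $f_0,\dots,f_k$ now be as in the theorem. Split $f_k$ into its mean and a function of mean zero. The constant part gives the main term, by the case $k-1$. After rescaling by $2$, we may therefore assume that $\mathbb Ef_k=0$.

Suppose for a contradiction that $\mathbb E_g|\mathbb E_x\prod_nf_n(xg^n)|$ is large. For suitable phases $w(g)$, this quantity equals $\mathbb Ef_0\Psi$, where
$$\Psi(x)=\mathbb E_g\,w(g)\prod_{n=1}^kf_n(xg^n).$$
By (10), $\mathbb E\Psi$ is negligible. By Cauchy–Schwarz,
$$\|\Psi\|_2^2=\mathbb E_{x,g}\,w(g)\overline{\Psi(x)}\prod_{n=1}^kf_n(xg^n)$$
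is large. By (1) and Lemma 4, $\|\Psi\|_T$ is large for some torus $T$. Hence $\mathbb E_x\|t\mapsto\Psi(atx)\|_{U^{k+1}(T^*)}$ is large for a large set of $a\in G$.

For each such $a$, the family $F_x(t)=\Psi(atx)$ has the form required in Lemma 13, with $H=T^*$ and the functions $(t,y)\mapsto f_n(aty)$. Applying that lemma $k$ times gives a $1$-bounded $\psi_a$ for which $\mathbb E_x|\mathbb E_t\psi_a(t)\Psi(atx)|^2$ is large. Expand the square, use the triangle inequality to remove $\psi_a$, and average over $a$. We find that
$$\mathbb E_{a\in G,\,t\in T^*}\big|\mathbb E_y\Psi(ata^{-1}y)\overline{\Psi(y)}\big|$$
is large.

By (2) and the case $k=1$, this quantity is at most $O(|\mathbb E\Psi|^2)$ plus a negligible term. Since $\mathbb E\Psi$ is negligible, this is a contradiction. ∎
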